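\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\ub}{\overline{\mathbf{u}}}
\newcommand{\tb}{\overline{\vartheta}}
\newcommand{\vU}{\mathbf{U}}
\newcommand{\Ub}{\overline{\mathbf{U}}}
\newcommand{\vV}{\mathbf{V}}
\newcommand{\vW}{\mathbf{W}}
\newcommand{\vZ}{\mathbf{Z}}
\newcommand{\vd}{\mathbf{d}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Div}{\mathrm{div}_x}
\newcommand{\Grad}{\nabla_x}
\newcommand{\dd}{\,\mathrm{d}}
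\newcommand{\va}[1]{\left\langle #1\right\rangle}
\newcommand{\jump}[1]{[\![#1]\!]}
\newcommand{\bProof}{\noindent{\bf Proof: }}
\newcommand{\qed}{\par\medskip\rightline{Q.E.D.}\medskip}

\title{The incompressible Euler limit of the Boltzmann equation for ill-prepared data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider DiPerna--Lions solutions of the hard sphere Boltzmann equation in $\R^3$, with Mach number $\ep$ and Knudsen number $\ep^q$. The initial fluctuations of density, velocity and temperature obey no compatibility condition. If $1<q<5/3$, the limit is the incompressible Euler system together with a transport equation for the temperature, for as long as this system has a regular solution. If the data converge at a suitable algebraic rate, the same holds, with a rate, for all $1<q<2$. Neither the local conservation of energy nor any bound on large velocities is assumed.
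\end{abstract}

\section{Introduction}

The derivation of fluid equations from the kinetic theory of gases is a part of Hilbert's sixth problem, see the monograph \cite{SRbook}. The equations obtained depend on the relative size of the Mach and Knudsen numbers, whose quotient is the Reynolds number. We deal with the regime where the Mach number equals $\ep$ and the Knudsen number equals $\ep^q$, with $q>1$. The Reynolds number $\ep^{1-q}$ then tends to infinity, and the gas should move like an ideal incompressible fluid.

\medskip\noindent
The distribution $f=f(t,x,v)$ of a gas of hard spheres in $\R^3$ obeys the scaled \emph{Boltzmann equation}
\begin{equation}\label{B}
\ep\,\partial_t f+v\cdot\Grad f=\frac1{\ep^q}Q(f,f),\qquad
Q(f,f)=\int_{\R^3}\int_{S^2}(f'f_*'-ff_*)\,|v-v_*|\dd\sigma\dd v_* .
\end{equation}
Here $\mathrm{d}\sigma$ is the uniform probability measure on the sphere, and $f_*,f',f'_*$ are the values of $f$ at $v_*$ and at
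\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
Near the equilibrium $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$, the formal analysis of Bardos, Golse and Levermore \cite{BGL} gives
\[
f\approx M\Big(1+\ep\Big(\ub\cdot v+\tb\,\frac{|v|^2-5}2\Big)\Big),
\]
where the velocity $\ub$ and the temperature fluctuation $\tb$ solve the \emph{Euler system}
\begin{equation}\label{E}
\Div\ub=0,\qquad \partial_t\ub+\ub\cdot\Grad\ub+\Grad\overline p=0,\qquad \partial_t\tb+\ub\cdot\Grad\tb=0 .
\end{equation}
The density fluctuation is $-\tb$. Initial data are called \emph{ill-prepared} if they need not satisfy this relation or the incompressibility constraint. They generate acoustic waves of speed of order $1/\ep$.

\medskip\noindent
The programme set out in \cite{BGL} is to justify such limits for the renormalized solutions of DiPerna and Lions \cite{DL}, using the physical a priori bounds only. For $q=1$ the limit is the Navier--Stokes--Fourier system, and the programme was completed by Golse and Saint-Raymond \cite{GSR1}, \cite{GSR2}, see also Levermore and Masmoudi \cite{LeMa}. For $q>1$, the relative entropy method led to conditional results of Golse \cite{BGP} and of Lions and Masmoudi \cite{LM}. Saint-Raymond \cite{SR1} removed the conditions for data with a solenoidal velocity and \emph{no fluctuation of density or temperature}. She treated general data in \cite{SR2}, but only for solutions satisfying an additional bound on large velocities, pointwise in $(t,x)$, which renormalized solutions are not known to satisfy. Whether such a hypothesis can be dispensed with has remained open, cf.\ \cite[Chapter 5]{SRbook}. To the best of our knowledge, this is so for every $q>1$, and even for temperature fluctuations without acoustic waves. Results of a different nature, on smooth solutions built from asymptotic expansions, may be found in \cite{DEL}, \cite{JK}.

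\medskip\noindent
Two obstacles have to be overcome:
\begin{itemize}
\item Both the temperature mode and the acoustic waves involve the balance of energy. Renormalized solutions are not known to conserve energy locally. Their heat flux, a moment of order three, is not even known to be integrable.
\item One may use instead the moments of a bounded function of $f/M$. Their fluxes are harmless, but their balance laws contain \emph{conservation defects}. Up to logarithms, the entropy inequality bounds these defects by the square root of the Reynolds number, which diverges as soon as $q>1$.
\end{itemize}
In our approach, the equations are written as an acoustic system with singular sources, and are localized to a region whose size is a negative power of $\ep$. For $q\ge5/3$, the decay of the acoustic waves is then played, with its exact rate, against the singular factors, following an idea used by Feireisl, Gallagher, G\'erard-Varet and Novotn\'y \cite{FGGN} for rotating compressible fluids. The wave equation itself is used to cancel the remaining part of the convective term. The last two devices go back to Desjardins and Grenier \cite{DG}, and to Lions and Masmoudi \cite{LMloc} and Gallagher and Saint-Raymond \cite{GaSR}, respectively. As in \cite{Mas}, \cite{SR2}, the waves are included in the relative entropy.

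\medskip\noindent
In our problem the singular source is the conservation defect, and its estimate is the main new point. We split $f-M$ into an essential part and a \emph{non-negative} residual part. The mass--momentum tensor of the residual part is positive, and its space-time divergence is exactly the defect of mass and momentum. Serre's compensated integrability \cite{Se1}, \cite{Se2} therefore bounds its determinant by the defects. Conversely, we prove that all the defects, that of the energy included, are bounded by this determinant and the entropy dissipation. The two inequalities close if the Reynolds number times the cube root of the relative entropy is small. This leads to two situations.
\begin{itemize}
\item \textsc{The case $1<q<5/3$.}

The smallness condition follows from the entropy inequality alone. A qualitative decay of the acoustic waves suffices, and no rate of convergence of the data is needed.

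\item \textsc{The case $5/3\le q<2$.}

The smallness condition has to be propagated in time. Every error, in particular the one due to the acoustic waves, must now beat the singular factor $\ep^{5-3q}$. This is where the rate of decay is needed.
\end{itemize}
Section \ref{s:prel} contains the definition of the solutions, the uniform bounds and the main results. Section \ref{s:one} develops the estimates common to both cases and settles the first one. The second case is treated in Section \ref{s:two}.

\section{Preliminaries and statement of the main results}\label{s:prel}

\subsection{Main assumptions}

We set $w(v)=(1+|v|^2)^{1/2}$ and, for functions of $v$,
\[
\va{h}=\int_{\R^3}hM\dd v,\qquad \|h\|^2=\va{h^2},\qquad \|h\|_w^2=\va{wh^2}.
\]
With $\vU=[\vr,\vu,\vt]\in\R^5$ we associate the \emph{collision invariant}
\[
\psi_{\vU}(v)=\vr+\vu\cdot v+\vt\,\frac{|v|^2-3}2 .
\]
We equip $\R^5$ with the scalar product $\vU\cdot\vU'=\va{\psi_\vU\psi_{\vU'}}=\vr\vr'+\vu\cdot\vu'+\frac32\vt\vt'$. The symbol $(\cdot|\cdot)$ stands for the integral in $x$ of a scalar product. The orthogonal projection of $L^2(M\mathrm{d}v)$ onto the collision invariants is denoted by $\Pi$, and $h^\perp=h-\Pi h$.

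\medskip\noindent
The \emph{relative entropy} is
\[
H(f|g)=\int_{\R^3}\int_{\R^3}g\,\phi(f/g)\dd v\dd x,\qquad \phi(z)=z\log z-z+1\ge(\sqrt z-1)^2 .
\]
We fix an arbitrary field
\begin{equation}\label{U0}
\vU_0=[\vr_0,\vu_0,\vt_0]\in W^{3,2}(\R^3;\R^5)
\end{equation}
and consider initial data $f_{0,\ep}\ge0$ such that
\begin{equation}\label{data}
\cE_{0,\ep}:=\frac1{\ep^2}H\big(f_{0,\ep}\,\big|\,Me^{\ep\psi_{\vU_0}}\big)\to0\quad\mbox{as }\ep\to0 .
\end{equation}
Up to $O(\ep^2)$, the local Maxwellian $Me^{\ep\psi_{\vU_0}}$ has density $1+\ep\vr_0$, velocity $\ep\vu_0$ and temperature $1+\ep\vt_0$. Young's inequality $a(y-1)\le\phi(y)+e^a-1-a$, applied to $y=ze^{-a}$, gives $\phi(z)\le2e^a\phi(ze^{-a})+(e^a-1)^2$. Hence (\ref{data}) implies $H(f_{0,\ep}|M)\le C\ep^2$.

Here and below, $\ep$ is small enough, and $C$, $c$ are positive constants independent of $\ep$.

\subsection{Renormalized solutions}\label{s:ren}

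The measure $\mathrm{d}\mu=|v-v_*|\dd\sigma\dd v_*\dd v$ on the set of collisions is invariant under the exchange of the two particles, and under the exchange of $(v,v_*)$ and $(v',v_*')$. The \emph{entropy dissipation} is
\begin{equation}\label{D}
D=\frac14\int(f'f_*'-ff_*)\log\frac{f'f_*'}{ff_*}\dd\mu\ \ge\ \int\Big(\sqrt{f'f_*'}-\sqrt{ff_*}\Big)^2\dd\mu .
\end{equation}
A non-negative $f\in C([0,\infty);L^1_{\rm loc}(\R^3\times\R^3))$ with $f(0)=f_{0,\ep}$ is a \emph{renormalized solution} of (\ref{B}) if, with $G=f/M$:
\begin{itemize}
\item for every $\Gamma\in C^1_c[0,\infty)$, in the sense of distributions,
\begin{equation}\label{ren}
M(\ep\partial_t+v\cdot\Grad)\Gamma(G)=\ep^{-q}\,\Gamma'(G)Q(f,f);
\end{equation}
\item there are measures $\fm(t)$ on $\R^3$, with values in the non-negative symmetric matrices, such that, in the sense of distributions,
\begin{equation}\label{cons}
\begin{aligned}
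&\ep\partial_t\int f\dd v+\Div\int fv\dd v=0,\\
&\ep\partial_t\int fv\dd v+\Div\Big(\int f\,v\otimes v\dd v+\fm\Big)=0;
\end{aligned}
\end{equation}
\item for a.a.\ $t>0$,
\begin{equation}\label{ent}
H(f(t)|M)+\frac12\int_{\R^3}\mathrm{tr}\,\fm(t)+\frac1{\ep^{1+q}}\int_0^t\!\!\int_{\R^3}D\dd x\dd t'\le H(f_{0,\ep}|M).
\end{equation}
\end{itemize}
Such a solution exists whenever $H(f_{0,\ep}|M)<\infty$. This is the theorem of DiPerna and Lions \cite{DL}, extended to the present behaviour at infinity in \cite{Li}, and completed by the defect measure $\fm$ in \cite{LM}. See also \cite[Chapter 2]{SRbook}.

\subsection{Uniform bounds}

We shall use throughout the quantities
\[
h=\sqrt G-1,\qquad s=\|h\|,\qquad \sH=\va{\phi(G)},
\]
the last two being functions of $(t,x)$. By the lower bound on $\phi$ and Young's inequality,
\begin{equation}\label{mom}
s^2\le\sH,\qquad \va{w^2G}\le C(1+\sH),
\end{equation}
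while (\ref{ent}) yields
\begin{equation}\label{unif}
\mathop{\rm ess\,sup}_{t>0}\int_{\R^3}\sH\dd x\le C\ep^2,\qquad \int_0^\infty\!\!\int_{\R^3}D\dd x\dd t\le C\ep^{3+q}.
\end{equation}
Fix $\gamma\in C^2[0,\infty)$ such that
\[
\gamma(z)=|z-1|^3\ \mbox{ for }z\le\tfrac32,\qquad \gamma>0\ \mbox{ on }[\tfrac32,2],\qquad \gamma(z)=z-1\ \mbox{ for }z\ge2,
\]
and put $\beta(z)=z-1-\gamma(z)$. Thus
\[
G-1=\beta(G)+\gamma(G).
\]
We call $\beta(G)$ the \emph{essential} part and $\gamma(G)$ the \emph{residual} part. The function $\beta$ vanishes on $[2,\infty)$, and
\begin{equation}\label{gam}
c\min\{|h|^3,h^2\}\le\gamma(G)\le C\min\{|h|^3,h^2\}.
\end{equation}
Moreover $\beta(G)=F(h)$, where $F(y)=\beta((1+y)^2)$ is bounded and Lipschitz on $\R$, with
\begin{equation}\label{F}
|F(y)-2y|\le Cy^2,\qquad |F(y)-2y-y^2|\le C|y|^3 .
\end{equation}
Our macroscopic unknown $\vV_\ep=[\vr_\ep,\vu_\ep,\vt_\ep]$ is defined by
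\[
\psi_{\vV_\ep}=\ep^{-1}\Pi\beta(G).
\]
Since $|\vV_\ep|\le Cs/\ep$, it is bounded in $L^\infty(0,\infty;L^2(\R^3))$. It is weakly continuous in time.

\subsection{Main results}

The \emph{acoustic operator}
\[
L[\vr,\vu,\vt]=\Big[\Div\vu,\ \Grad(\vr+\vt),\ \frac23\Div\vu\Big]
\]
is skew-adjoint in $L^2(\R^3;\R^5)$. The orthogonal projection of $\vU_0$ onto its kernel is $[-\tb_0,\ub_0,\tb_0]$, where $\ub_0$ is the solenoidal part of $\vu_0$ and $\tb_0=\frac35\vt_0-\frac25\vr_0$. By the classical theory \cite{Ka}, system (\ref{E}) with data $(\ub_0,\tb_0)$ has a unique maximal solution, with
\[
\Ub:=[-\tb,\ub,\tb]\in C([0,T^*);W^{3,2})\cap C^1([0,T^*);W^{2,2}).
\]
We define the acoustic wave $\vW_\ep$ and the reference field $\vU_\ep$ by
\begin{equation}\label{W}
\ep\partial_t\vW_\ep+L\vW_\ep=0,\quad \vW_\ep(0)=\vU_0-\Ub(0),\qquad \vU_\ep=\Ub+\vW_\ep .
\end{equation}

\subsubsection{General data ($1<q<5/3$)}

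\begin{Theorem}\label{T1}
Let $1<q<5/3$ and $T<T^*$. Let $f_\ep$ be any renormalized solutions of (\ref{B}) whose initial data satisfy (\ref{U0}), (\ref{data}). Then
\[
\mathop{\rm ess\,sup}_{t\in(0,T)}\ \frac1{\ep^2}H\big(f_\ep(t)\,\big|\,Me^{\ep\psi_{\vU_\ep(t)}}\big)\to0 .
\]
Moreover, for every $t_0\in(0,T)$ and every compact $K\subset\R^3$,
\begin{equation}\label{conv}
\frac{f_\ep-M}\ep\to M\Big(\ub\cdot v+\tb\,\frac{|v|^2-5}2\Big)\quad\mbox{in }L^\infty\big(t_0,T;L^1(K\times\R^3;w^2\dd x\dd v)\big),
\end{equation}
where $(\ub,\tb)$ is the solution of (\ref{E}) with data $(\ub_0,\tb_0)$.
\end{Theorem}

\subsubsection{Data converging at an algebraic rate ($1<q<2$)}

\begin{Theorem}\label{T2}
Let $1<q<2$ and $T<T^*$. Suppose that $\vU_0\in W^{3,2}\cap W^{4,1}(\R^3;\R^5)$ and that
\[
\cE_{0,\ep}\le C\ep^\alpha\quad\mbox{for some }\alpha>\max\{0,3q-5\}.
\]
Then any renormalized solutions $f_\ep$ with these data satisfy (\ref{conv}), and
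\[
\mathop{\rm ess\,sup}_{t\in(0,T)}\ \frac1{\ep^2}H\big(f_\ep(t)\,\big|\,Me^{\ep\psi_{\vU_\ep(t)}}\big)\le C\big(\ep^\alpha+\ep^{q-1}\big).
\]
\end{Theorem}

\begin{Remark}
The data $f_{0,\ep}$ are restricted only through their entropy. They may be unbounded, contain vacuum, and have infinite moments of every order larger than two. The term $\ep^{q-1}$ in Theorem \ref{T2} is the inverse of the Reynolds number.
\end{Remark}

\begin{Remark}
We do not reach all $q>1$. The problem remains open for $q\ge2$, and for $5/3\le q<2$ if the data converge more slowly than Theorem \ref{T2} requires. For the special data of \cite{SR1}, no upper bound on $q$ is needed.
\end{Remark}

\section{General data: Proof of Theorem \ref{Tm1dummy}}\label{s:one}
\makeatletter\def\@currentlabel{1}\makeatother\label{Tm1dummy}

Until the last lines of this section we only assume $1<q<2$, (\ref{U0}) and (\ref{data}). We write $f$ for $f_\ep$ and put $R=|\log\ep|$, so that
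\begin{equation}\label{tail}
\va{1_{\{w>R\}}\,w^5e^{w^2/8}}\le Ce^{-R^2/4}\le\ep^{40}.
\end{equation}
The quantities to be estimated are
\[
\cE(t)=\frac1{\ep^2}\Big(H\big(f(t)\,\big|\,Me^{\ep\psi_{\vU_\ep(t)}}\big)+\frac12\int_{\R^3}\mathrm{tr}\,\fm(t)\Big),\qquad
\cD(t)=\frac1{\ep^{3+q}}\int_0^t\!\!\int_{\R^3}D\dd x\dd t' .
\]

\subsection{Preliminary results}

The estimates of this subsection hold at each point $(t,x)$ where $\sH$ and $D$ are finite. We shall use the elementary inequality
\begin{equation}\label{el}
\min\{|y+z|^k,|y+z|^2\}\le16\,(|y|^k+z^2),\qquad k=3,4 .
\end{equation}

\subsubsection{Relative entropy}

\begin{Lemma}\label{L1}
Let $\vU$ lie in a fixed bounded subset of $\R^5$. Put $a=\ep\psi_\vU$ and $\sH_\vU=\va{e^a\phi(Ge^{-a})}$. Then
\begin{gather}
\min\{s,1\}^3\le C(\sH_\vU+\ep^3|\vU|^3),\qquad \|\beta(G)-a\|^2\le C(\sH_\vU+\ep^4|\vU|^4),\label{r1}\\
\va{w^2\gamma(G)}\le CR^2(\sH_\vU+\ep^3|\vU|^3)+C\ep^{20}s .\label{r2}
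\end{gather}
\end{Lemma}

\bProof
Let $k=e^{a/2}-1$. Then $\|h-k\|^2\le\sH_\vU$. Since $|a|\le C\ep|\vU|w^2$, we also have $\va{|k|^3}\le C\ep^3|\vU|^3$ and $\|k^2\|+\|2k-a\|\le C\ep^2|\vU|^2$. The first inequality in (\ref{r1}) follows from $s\le\|k\|+\|h-k\|$ and (\ref{el}). The second follows from (\ref{F}) and $\|F(h)-F(k)\|\le C\|h-k\|$.

By (\ref{gam}) and (\ref{el}), $\gamma(G)\le C(|k|^3+|h-k|^2)$. This takes care of the set $\{w\le R\}$ in (\ref{r2}). Let $w>R$. If $\log G\ge w^2/8$, then
\[
e^a\phi(Ge^{-a})\ge G(\log G-a-1)\ge w^2G/16\ge w^2\gamma(G)/16 .
\]
Otherwise $\gamma(G)\le Ch^2\le C|h|e^{w^2/16}$, and we use the Cauchy--Schwarz inequality and (\ref{tail}).
\qed

\subsubsection{Fluxes}

Write $\jump{g}=g'+g_*'-g-g_*$, and let $\|\cdot\|_\mu$ be the norm of $L^2(MM_*\mathrm{d}\mu)$. We recall the coercivity of the linearized hard sphere operator (see \cite{GSR2}, \cite[Chapter 3]{SRbook}):
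\begin{equation}\label{gap}
\|g^\perp\|_w\le C\,\|\jump{g}\|_\mu\quad\mbox{whenever }\|g\|_w<\infty .
\end{equation}
The components of
\[
\zeta_1=v\otimes v-\frac{|v|^2}3\mathbb I,\qquad \zeta_2=\frac{|v|^2-5}2\,v
\]
are orthogonal to the collision invariants. The use of $\sqrt G$ in the next lemma comes from \cite{SR1}, \cite{GSR2}.

\begin{Lemma}\label{L2}
There is $s_0\in(0,1)$ such that
\begin{equation}\label{relax}
\|h^\perp\|_w\le C(s^2+\sqrt D)\quad\mbox{if }s\le s_0 .
\end{equation}
Moreover, for any value of $s$ and $j=1,2$,
\begin{equation}\label{flux}
\Big|\va{\beta(G)\zeta_j}-\frac12\va{(\Pi\beta(G))^2\zeta_j}\Big|\le C\big(\sqrt D+\min\{s,1\}^3\big).
\end{equation}
\end{Lemma}

\bProof
By (\ref{D}), the function
\begin{equation}\label{delta}
\delta:=\sqrt{G'G_*'}-\sqrt{GG_*}=\jump h+h'h_*'-hh_*
\end{equation}
satisfies $\|\delta\|_\mu^2\le D$. Since $|v-v_*|\le w+w_*$, we have $\|g\,\tilde g_*\|_\mu\le\|g\|_w\|\tilde g\|+\|g\|\|\tilde g\|_w$ for any $g$, $\tilde g$. Thus (\ref{gap}) gives
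\[
\|h^\perp\|_w\le C\sqrt D+Cs(s+\|h^\perp\|_w).
\]
The left-hand side is finite by (\ref{mom}), so (\ref{relax}) follows.

If $s>s_0$, (\ref{flux}) holds because $\beta$ is bounded. Let $s\le s_0$ and $h_0=\Pi h$. Squaring the relation $h_0'+h_{0*}'=h_0+h_{0*}$ and using (\ref{delta}), we get
\[
\jump{h-\tfrac12h_0^2}=\delta-(h'h_*'-h_0'h_{0*}')+(hh_*-h_0h_{0*}).
\]
As $hh_*-h_0h_{0*}=h^\perp h_*+h_0h^\perp_*$ and $\|h^\perp\|\le s$, each of the last two terms has norm at most $Cs\|h^\perp\|_w$. Hence, by (\ref{gap}) and (\ref{relax}), the polynomial $k=h_0+\frac12(h_0^2)^\perp$ satisfies $\|h-k\|\le C(s^3+\sqrt D)$. Since $F$ is Lipschitz, (\ref{F}) applied to $k$ yields
\[
\big\|\beta(G)-2h_0-(h_0^2)^\perp-h_0^2\big\|\le C(s^3+\sqrt D).
\]
It follows that $\va{\beta(G)\zeta_j}=2\va{h_0^2\zeta_j}+O(s^3+\sqrt D)$ and $\|\Pi\beta(G)-2h_0\|\le C(s^2+\sqrt D)$. Together with $\|\Pi\beta(G)\|\le Cs$, this proves (\ref{flux}).
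\qed

\subsubsection{Conservation defects}

The \emph{conservation defect} $\vd\in\R^5$ is defined by
\[
\vd\cdot\vU=\int(f'f_*'-ff_*)\,\beta'(G)\,\psi_\vU\dd\mu\quad\mbox{for all }\vU\in\R^5 ,
\]
where $\beta'$ is the derivative of $\beta$. For a given collision, let $z$ run through the four velocities $v,v_*,v',v_*'$, and set
\[
\Lambda=\max_z\,w(z)1_{\{G(z)\le2\}},\qquad \Theta=\max_z\,\min\{h(z)^2,1\}.
\]
The collisions contributing to $\vd$ are counted by the rate
\[
B=\int_{\{\Lambda>0\}}\Theta^2\min\{ff_*,f'f_*'\}\dd\mu .
\]
The next lemma is a variant of the symmetrization argument of Golse and Levermore \cite{GL}.

\begin{Lemma}\label{L3}
We have $\int|f'f_*'-ff_*|\,|\beta'(G)|\,w^2\dd\mu\le C(1+\sH+D)$, and
\[
|\vd|\le CR^2\big(D+\sqrt{DB}\big)+C\ep^{20}\sqrt{B(1+\sH)} .
\]
\end{Lemma}

\bProof
Put $a=f'f_*'$ and $b=ff_*$. Distinguishing whether or not $|\log(a/b)|\ge\Lambda^2/16$, we find
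\begin{equation}\label{young}
\Lambda^2|a-b|\le16(a-b)\log(a/b)+\Lambda^2e^{\Lambda^2/16}\min\{a,b\}.
\end{equation}
By the symmetries of $\mu$ and (\ref{mom}), for any function $\Psi\ge0$,
\begin{equation}\label{sym}
\int_{\{\Lambda>0\}}\Psi(\Lambda)\min\{a,b\}\dd\mu\le4\int_{\{G\le2\}}\Psi(w)ff_*\dd\mu\le C(1+\sH)\va{w\Psi(w)} .
\end{equation}
These two inequalities give the first assertion. We may therefore symmetrize:
\[
\vd\cdot\vU=-\frac14\int(a-b)\,\jump{\beta'(G)\psi_\vU}\dd\mu .
\]
We claim that $|\jump{\beta'(G)\psi_\vU}|\le C|\vU|\Lambda^2\Theta$. If $G>2$ at one of the four velocities, then $\Theta\ge c$, and the claim holds because $\beta'=0$ on $[2,\infty)$. Otherwise $w\le\Lambda$ and $|\gamma'(G)|\le C\Theta$ at all four velocities, and $\jump{\beta'(G)\psi_\vU}=-\jump{\gamma'(G)\psi_\vU}$. Consequently,
\[
|\vd|\le C\int\Lambda^2\Theta\,|a-b|\dd\mu .
\]
On $\{0<\Lambda\le R\}$ we use
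\[
|a-b|=(\sqrt a-\sqrt b)^2+2\sqrt{\min\{a,b\}}\,|\sqrt a-\sqrt b|
\]
and obtain $CR^2(D+\sqrt{DB})$. On $\{\Lambda>R\}$ we multiply (\ref{young}) by $\Theta\le1$. The first term gives $CD$. To the second we apply the Cauchy--Schwarz inequality, then (\ref{sym}) with $\Psi(\lambda)=1_{\{\lambda>R\}}\lambda^4e^{\lambda^2/8}$, and (\ref{tail}).
\qed

\noindent
We now introduce the mass--momentum tensor of the residual part, a non-negative symmetric $4\times4$ matrix:
\[
\bA=\va{\gamma(G)\,(1,v)\otimes(1,v)},\qquad S=(\det\bA)^{1/3}.
\]

\begin{Proposition}\label{P1}
There is a constant $C$, depending only on $\gamma$, such that
\[
B\le C\big(D+\min\{S,\sH\}\big).
\]
\end{Proposition}
The proof is given in Section \ref{s:rate}. Combining this with Lemma \ref{L3}, we obtain
\begin{equation}\label{dpoint}
|\vd|\le CR^2\Big(D+\sqrt{D\min\{S,\sH\}}\Big)+C\ep^{20}\big(\sqrt{D+\sH}+D+\sH\big).
\end{equation}
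In particular $\vd\in(L^1+L^2)((0,T)\times\R^3)$ for each $\ep$.

\subsection{Acoustic waves}

\subsubsection{Acoustic equation}

For a field $\Phi=[\Phi_\vr,\Phi_\vu,\Phi_\vt]$, direct computation gives
\[
v\cdot\Grad\psi_\Phi=\psi_{L\Phi}+\zeta_1:\Grad\Phi_\vu+\zeta_2\cdot\Grad\Phi_\vt .
\]
For $\vV=[\vr,\vu,\vt]$ we have $\frac12\va{\psi_\vV^2\zeta_1}=\vu\otimes\vu-\frac13|\vu|^2\mathbb I$ and $\frac12\va{\psi_\vV^2\zeta_2}=\frac52\vt\vu$. Accordingly, the convective term is
\[
\cN(\vV;\Phi)=\int_{\R^3}\Big(\big(\vu\otimes\vu-\tfrac13|\vu|^2\mathbb I\big):\Grad\Phi_\vu+\tfrac52\vt\,\vu\cdot\Grad\Phi_\vt\Big)\dd x .
\]
We take $\Gamma=\beta$ in (\ref{ren}) and test on $\ep^{-2}\psi_\Phi$. The quadratic growth in $v$ is allowed by the first assertion of Lemma \ref{L3} and the boundedness of $\beta$. Using (\ref{flux}), we obtain an acoustic equation with sources:
\begin{equation}\label{ac}
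\begin{aligned}
\Big[(\vV_\ep|\Phi)\Big]_0^t=\int_0^t\Big(&\big(\vV_\ep\,\big|\,\partial_t\Phi+\ep^{-1}L\Phi\big)+\cN(\vV_\ep;\Phi)\\
&+(\mathbb F_\ep|\Grad\Phi)+\ep^{-2-q}(\vd|\Phi)\Big)\dd t',
\end{aligned}
\end{equation}
where
\[
|\mathbb F_\ep|\le C\ep^{-2}\big(\sqrt D+\min\{s,1\}^3\big).
\]
By density, (\ref{ac}) holds for all $\Phi\in C([0,T];W^{3,2})\cap C^1([0,T];W^{2,2})$. If $\Phi$ is bounded in $C([0,T];W^{3,2})$ uniformly in $\ep$, then (\ref{r1}) gives
\begin{equation}\label{Fest}
\begin{aligned}
\int_0^t|(\mathbb F_\ep|\Grad\Phi)|\dd t'&\le C\sqrt{\ep^{q-1}\cD(t)}+C\int_0^t(\cE+\ep)\dd t'\\
&\le\frac12\cD(t)+C\ep^{q-1}+C\int_0^t\cE\dd t' .
\end{aligned}
\end{equation}

\subsubsection{Decay}

The group generated by $L$ is unitary in $W^{3,2}$. Hence $\vW_\ep$ is bounded in $W^{3,2}\subset W^{1,\infty}$, uniformly in $t$ and $\ep$. In Fourier variables,
\[
\widehat{\vW}_\ep(t,\xi)=\sum_\pm\exp\Big(\pm\mathrm i\sqrt{5/3}\,|\xi|\,t/\ep\Big)P_\pm(\xi)\widehat\vU_0(\xi),
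\]
with matrices $P_\pm$ that are homogeneous of degree zero and smooth for $\xi\ne0$. The dispersive estimate for the wave equation in $\R^3$ (see \cite[Chapter 8]{BCD}) bounds the dyadic blocks as follows:
\[
\|\dot\Delta_j\vW_\ep(t)\|_{L^\infty}\le C\,\frac\ep t\,2^{2j}\|\dot\Delta_j\vU_0\|_{L^1},\qquad j\in\mathbb Z .
\]
Summing over $j$, we get
\begin{equation}\label{disp}
\|\vW_\ep(t)\|_{W^{1,\infty}}\le\frac{C\ep}{\ep+t}\,\|\vU_0\|_{W^{3,2}\cap W^{4,1}} .
\end{equation}
If $\vU_0$ belongs only to $W^{3,2}$, it follows by density that
\begin{equation}\label{disp0}
\sup_{t\ge t_0}\|\vW_\ep(t)\|_{W^{1,\infty}}\to0\ \mbox{ for each }t_0>0,\qquad \int_0^T\|\vW_\ep\|_{W^{1,\infty}}\dd t\to0 .
\end{equation}

\subsection{Analysis of the convective term}

$\bullet$ {\bf Step 1:}

\medskip\noindent
In the notation of Lemma \ref{L1},
\[
\sH_\vU=\sH-\va{a\beta(G)}-\va{a\gamma(G)}+\va{e^a-1-a},
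\]
and $\va{e^a-1-a}=\frac12\ep^2|\vU|^2+O(\ep^3|\vU|^3)$. We take $\vU=\vU_\ep$, integrate in $x$, and estimate $\va{a\gamma(G)}$ by (\ref{r2}). As $\ep R^2\to0$, we find that $\cE$ is bounded, and that
\[
\Big|\frac1{\ep^2}\int_{\R^3}(\sH_{\vU_\ep}-\sH)\dd x+(\vV_\ep|\vU_\ep)-\frac12(\vU_\ep|\vU_\ep)\Big|\le\frac12\cE+C\ep .
\]
The same holds at $t=0$ with $\cE_{0,\ep}$ in place of $\cE$. The fields $\Ub(t)$ and $\vW_\ep(t)$ are orthogonal and have constant $L^2$ norms, so $(\vU_\ep|\vU_\ep)$ is constant. The entropy inequality (\ref{ent}) therefore yields, for a.a.\ $t\in(0,T)$,
\begin{equation}\label{step1}
\frac12\cE(t)+\cD(t)\le2\cE_{0,\ep}+C\ep-\Big[(\vV_\ep|\vU_\ep)\Big]_0^t .
\end{equation}

\noindent
$\bullet$ {\bf Step 2:}

\medskip\noindent
Let $\overline p=(-\Delta)^{-1}\Div\Div(\ub\otimes\ub)$ and
\[
\vZ=\Big[\tfrac12|\ub|^2+\tfrac54\tb^2-\overline p,\ \ \tb\,\ub,\ \ 0\Big]\in C([0,T];W^{3,2})\cap C^1([0,T];W^{2,2}).
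\]
By (\ref{E}),
\[
\partial_t\Ub-L\vZ=-\Big[0,\ \ \ub\cdot\Grad\ub+\Grad\big(\tfrac12|\ub|^2+\tfrac54\tb^2\big),\ \ \tfrac53\ub\cdot\Grad\tb\Big].
\]
Expanding the quadratic form $\cN(\cdot\,;\Ub)$, and using $\Div\ub=0$ and $\cN(\Ub;\Ub)=0$, we deduce that
\begin{equation}\label{cancel}
\big(\vV_\ep\,\big|\,\partial_t\Ub-L\vZ\big)+\cN(\vV_\ep;\Ub)=\cN(\vV_\ep-\Ub;\Ub).
\end{equation}
The term $L\vZ$ will be supplied by the acoustic equation itself. Indeed, the test function
\[
\Phi_\ep=\vU_\ep-\ep\vZ
\]
satisfies $\partial_t\Phi_\ep+\ep^{-1}L\Phi_\ep=\partial_t\Ub-L\vZ-\ep\partial_t\vZ$. Writing $\vV_\ep-\Ub=(\vV_\ep-\vU_\ep)+\vW_\ep$, and using (\ref{r1}) and the $L^2$ bounds on $\vV_\ep$ and $\vW_\ep$, we get
\[
|\cN(\vV_\ep-\Ub;\Ub)|+|\cN(\vV_\ep;\vW_\ep-\ep\vZ)|\le C\big(\cE+\ep+\|\vW_\ep\|_{W^{1,\infty}}\big).
\]
Also, $(\vV_\ep|\vZ)$ and $(\vV_\ep|\partial_t\vZ)$ are bounded. Thus (\ref{ac}), (\ref{Fest}), (\ref{step1}) and (\ref{cancel}) imply
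\begin{equation}\label{step2}
\cE(t)+\cD(t)\le C\Big(\eta_\ep+\int_0^t\cE\dd t'+\frac1{\ep^{2+q}}\int_0^t\!\!\int_{\R^3}|\Phi_\ep||\vd|\dd x\dd t'\Big),
\end{equation}
where
\begin{equation}\label{eta}
\eta_\ep=\cE_{0,\ep}+\ep^{q-1}+\int_0^T\|\vW_\ep\|_{W^{1,\infty}}\dd t .
\end{equation}

\subsection{Handling the conservation defects}

\subsubsection{Localization}

There is a smooth weight $\omega=\omega_\ep(x)$ such that
\begin{equation}\label{omega}
0\le\omega\le1,\quad |\Grad\omega|\le\ep\,\omega,\quad \|\omega\|_{L^2}\le\ep^{-3},\quad |\Phi_\ep|\le C\omega\ \mbox{ on }[0,T]\times\R^3 .
\end{equation}
To see this, let $\omega_0(x)$ be the supremum of $|\Phi_\ep(t,y)|e^{-\ep|x-y|}$ over $t\in[0,T]$ and $y\in\R^3$. Then $\omega_0\le C$ and $\omega_0(x)\le e^{\ep|x-y|}\omega_0(y)$. Summing the Sobolev inequality over the cubes of a unit grid, we obtain
\[
\|\omega_0\|_{L^2}^2\le C\ep^{-3}\|\Phi_\ep\|^2_{W^{1,2}(0,T;W^{2,2})}\le C\ep^{-5}.
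\]
It remains to mollify $\omega_0$ at scale one and to divide by a constant. We set
\[
X(t)=\frac1{\ep^{1+q}}\int_0^t\!\!\int_{\R^3}\omega\,|\vd|\dd x\dd t' .
\]
By (\ref{dpoint}), $X$ is finite and continuous. The last term in (\ref{step2}) is at most $CX(t)/\ep$.

\subsubsection{Compensated integrability}

We use the following theorem of Serre \cite{Se1}, \cite{Se2}. If $\mathbb T$ is a smooth, compactly supported field of non-negative symmetric $4\times4$ matrices on $\R^4$, and $\mathrm{Div}$ denotes the row-wise divergence, then
\begin{equation}\label{serre}
\int_{\R^4}(\det\mathbb T)^{1/3}\le C\Big(\int_{\R^4}|\mathrm{Div}\,\mathbb T|\Big)^{4/3}.
\end{equation}
Let now $\mathbb T$ be a finite matrix-valued measure whose divergence is a finite measure, and suppose that $\mathbb T\ge\mathbb T_0\ge0$ with $\mathbb T_0\in L^1$. Then (\ref{serre}) holds with $\mathbb T_0$ on the left. This follows by truncation, mollification and Fatou's lemma, since the determinant is monotone on non-negative matrices. In \cite{Se1} the inequality is applied to the moments of $f$ itself. We apply it to the residual part.

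\begin{Proposition}\label{P2}
Let $t\le T$ and $Y\ge\ep$ be such that $\cE\le Y$ a.e.\ in $(0,t)$ and $\cD(t)\le Y$. Then
\[
\frac{X(t)}\ep\le CR^5\big(\ep+\ep^{5/3-q}\,Y^{1/3}\big)\,Y .
\]
\end{Proposition}

\bProof
We regard $\fm$ as a $4\times4$ matrix whose first row and column vanish. By (\ref{r2}), (\ref{unif}) and (\ref{omega}), for a suitable $C\geq 1$,
\begin{equation}\label{m}
\int_{\R^3}\omega\ \mathrm{tr}(\bA+\fm)\le m:=CR^2\ep^2Y\quad\mbox{a.e. in }(0,t).
\end{equation}
Recall that $M\gamma(G)=f-M-M\beta(G)$. We subtract from (\ref{cons}) the corresponding moments of (\ref{ren}) with $\Gamma=\beta$. In the variables $(\tau,x)$, where $\tau=t'/\ep$ is the acoustic time, this gives
\[
\mathrm{Div}_{\tau,x}(\bA+\fm)=-\ep^{-q}\int\beta'(G)Q(f,f)\,(1,v)\dd v ,
\]
and the right-hand side is bounded by $C\ep^{-q}|\vd|$.

Divide $(0,t)$ into at most $1+X(t)/m$ intervals, on each of which $X$ increases by at most $m$. Let $I$ be one of them. Take $\chi\in C_c^\infty(I/\ep)$ with $0\le\chi\le1$ and $\int|\chi'|\le2$, and put $\mathbb T=\chi(\tau)\omega(x)(\bA+\fm)$. The interval $I/\ep$ has length at most $T/\ep$, and $|\Grad\omega|\le\ep\omega$. Hence (\ref{m}) gives $\int|\mathrm{Div}\,\mathbb T|\le Cm$. Applying (\ref{serre}) and letting $\chi\to1$, we get
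\[
\int_I\int_{\R^3}\omega^{4/3}S\dd x\dd t'\le C\ep\,m^{4/3}.
\]
As $\omega^2\le\omega^{4/3}$, summation over the intervals yields
\begin{equation}\label{Sint}
\int_0^t\!\!\int_{\R^3}\omega^2S\dd x\dd t'\le C\ep\,m^{1/3}\big(m+X(t)\big).
\end{equation}
Next we multiply (\ref{dpoint}) by $\ep^{-1-q}\omega$ and integrate. The term $R^2D$ contributes at most $CR^2\ep^2Y\le Cm$. By (\ref{unif}) and (\ref{omega}), the terms with the factor $\ep^{20}$ contribute at most $\ep^3\le m$. The remaining term is estimated by the Cauchy--Schwarz inequality and (\ref{Sint}):
\[
X(t)\le Cm+CR^2\ep^{1-q/2}\,Y^{1/2}m^{1/6}\big(m+X(t)\big)^{1/2}.
\]
Since $X(t)$ is finite, $X(t)\le Cm+CR^4\ep^{2-q}\,Ym^{1/3}$. Inserting the value of $m$ completes the proof.
\qed

\subsection{The collision rate}\label{s:rate}

We now prove Proposition \ref{P1}. The underlying fact is that collisions scatter particles away from any given plane. A residual part with a small determinant must therefore dissipate entropy.

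\begin{Lemma}\label{L4}
Let $\ell$ be an affine function on $\R^3$, and put
\[
N(v,v_*)=\max\big\{|\ell(v)|,\ \tfrac12|\nabla\ell|\,|v-v_*|\big\}.
\]
For all $v$ and $v_*$, the set of $\sigma$ such that $\min\{|\ell(v')|,|\ell(v_*')|\}\ge N/12$ has measure at least $1/2$.
\end{Lemma}

\bProof
Put $a=\ell(\frac{v+v_*}2)$ and $b=\frac12|\nabla\ell||v-v_*|$, so that $N\le|a|+b$. Then $\ell(v')=a+by$ and $\ell(v_*')=a-by$, where $y$ is uniformly distributed in $[-1,1]$. The minimum in question equals $\big||a|-b|y|\big|$. If $|a|\ge2b$, it is at least $N/3$. Otherwise $N\le3b$, and the minimum is less than $b/4$ only when $|y|$ lies in an interval of length $1/2$.
\qed

\noindent
We write $M(E)=\int_EM\dd v$. The collision invariants form a finite-dimensional space of polynomials. By compactness of its unit sphere,
\begin{equation}\label{ball}
\sup_{|\vU|=1}M\big(\{|\psi_\vU|<\lambda\}\big)\to0\quad\mbox{as }\lambda\to0 .
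\end{equation}
Note also that the least eigenvalue of $\bA$ is the minimum of $\va{\gamma(G)\ell^2}$ over the affine functions $\ell$ with $\|\ell\|=1$. Finally, (\ref{mom}) and the symmetries of $\mu$ give
\begin{equation}\label{B1}
B\le4\int_{\{G\le2\}}ff_*\dd\mu\le C\va{wG}\le C(1+\sH).
\end{equation}
We distinguish three cases. The constant $s_0$ of Lemma \ref{L2} may be decreased in the first case, and a small constant $\kappa>0$ is fixed in the second.

\begin{itemize}
\item {\bf Small fluctuations: $s\le s_0$.}
\end{itemize}
Put $J_k=\va{w^kG\min\{h^4,1\}}$. By (\ref{el}),
\[
G\min\{h^4,1\}\le4\min\{h^4,h^2\}\le C\big((\Pi h)^4+(h^\perp)^2\big),
\]
so (\ref{relax}) gives $J_0\le J_1\le C(s^4+D)$. Moreover $J_0\le\va G\le4$, and $\va{wG}\le C+J_1$ because $G\le4$ where $|h|\le1$. By symmetry,
\[
B\le4\int\min\{h^4,1\}ff_*\dd\mu\le4\big(\va GJ_1+\va{wG}J_0\big)\le CJ_1\le C(s^4+D).
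\]
Since $s^4\le\sH$, it remains to show that $s^4\le CS$ when $D<s^4$. In that case $\|h^\perp\|\le Cs^2$, and $\|\Pi h\|\ge s/2$ if $s_0$ is small. Let $\ell$ be affine with $\|\ell\|=1$. By (\ref{ball}), there is an absolute constant $c_1>0$ such that $|\Pi h|\ge2c_1s$ and $|\ell|\ge c_1$ on a set of $M$-measure at least $1/2$. By Chebyshev's inequality, $M(\{|h^\perp|>c_1s\})\le Cs^2\le1/4$ if $s_0$ is small. Thus $|h|\ge c_1s$ and $|\ell|\ge c_1$ on a set of measure at least $1/4$. Now (\ref{gam}) gives $\va{\gamma(G)\ell^2}\ge cs^3$. Hence $\bA\ge cs^3\,\mathbb I$ and $S\ge cs^4$.

\medskip\noindent
In the two remaining cases $\sH\ge s_0^2$, so (\ref{B1}) already gives $B\le C\sH$. We only have to prove that $B\le C(D+S)$.

\begin{itemize}
\item {\bf Degenerate tensor: $s>s_0$, and $\bA$ has an eigenvalue less than $\kappa$.}
\end{itemize}
Choose an affine $\ell$ with $\|\ell\|=1$ and $\va{\gamma(G)\ell^2}<\kappa\le1$. Since $M(\{|v|\le2\})>0.7$, (\ref{ball}) provides an absolute constant $c_2>0$ such that $M(\{|v|\le2,\ |\ell|\ge12c_2\})\ge0.6$. Let $g=h1_{\{|\ell|\ge c_2\}}$. By (\ref{gam}), $h^2\le C(\gamma(G)+\gamma(G)^{2/3})$, and therefore
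\[
\|g\|^2\le C\kappa^{2/3}.
\]
For small $\kappa$, the set $E=\{|v|\le2,\ |\ell|\ge12c_2,\ |h|\le1/2\}$ thus satisfies $M(E)\ge1/2$. In particular $\int_E|v-v_*|M\dd v\ge cw_*$ for all $v_*$.

Let $\mathcal C$ be the set of collisions with $v\in E$, $|\ell(v')|\ge c_2$ and $|\ell(v_*')|\ge c_2$. By Lemma \ref{L4},
\[
\int_{\mathcal C}h_*^2\,MM_*\dd\mu\ge c\|h\|_w^2 .
\]
On $\mathcal C$ we have $1+h\ge1/2$, and (\ref{delta}) reads
\[
(1+h)h_*=-\delta-g+g'+g_*'+g'g_*' .
\]
The term $\delta$ contributes at most $CD$ to the above integral. The term $g$ contributes at most $C\|g\|^2$, because $|v|\le2$. In the last three terms we keep only the restriction $|v|\le2$ and exchange $(v,v_*)$ with $(v',v_*')$. The part of a sphere that lies in a ball of radius $2$ has area at most $16\pi$, so
\[
|v-v_*|\int_{S^2}1_{\{|v'|\le2\}}\dd\sigma\le|v-v_*|\min\Big\{1,\frac{16}{|v-v_*|^2}\Big\}\le4 .
\]
These three terms therefore contribute at most $C(\|g\|^2+\|g\|^4)$. Altogether,
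\[
\|h\|_w^2\le CD+C\kappa^{2/3},
\]
with $C$ independent of $\kappa$. We fix $\kappa$ so that the last term is at most $s_0^2/2$. Then $s_0^2\le\|h\|_w^2\le CD$, and (\ref{B1}) gives $B\le C(1+\|h\|_w^2)\le CD$.

\begin{itemize}
\item {\bf Non-degenerate tensor: $s>s_0$ and $\bA\ge\kappa\,\mathbb I$.}
\end{itemize}
Let $n=\int f\dd v$, which we may assume to be positive. Let $\bar v$ be the mean velocity of $f+M$, and let $p$ be the least eigenvalue of
\[
\mathbb P=\int(f+M)\,(v-\bar v)\otimes(v-\bar v)\dd v .
\]
Since $G+1\le3+2\gamma(G)$, the matrix $\int(f+M)(1,v)\otimes(1,v)\dd v$ is at most $(3/\kappa+2)\bA$. Its determinant is $(n+1)\det\mathbb P$. Hence
\begin{equation}\label{pS}
(n+1)^{1/3}p\le CS .
\end{equation}
Put $\ell(v)=e\cdot(v-\bar v)$, where $e$ is a unit eigenvector for $p$, and put $r=\sqrt{p/n}$. Then
\[
p\ge\va{\ell^2}\ge1,\qquad \int f\ell^2\dd v\le nr^2 .
\]
With $N$ as in Lemma \ref{L4}, consider the finite, non-increasing function
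\[
I(\lambda)=\int_{\{N\ge\lambda r\}}ff_*\dd\mu,\qquad\lambda\ge0 .
\]
Let $\lambda>0$ and $O=\{|\ell|\ge\lambda r/12\}$, so that $\int_Of\dd v\le144\,n/\lambda^2$. We use Lemma \ref{L4}, the inequality $ff_*\le2f'f_*'+2(\sqrt{f'f_*'}-\sqrt{ff_*})^2$, and the symmetry of $\mu$, to get
\[
I(\lambda)\le4\int_O\int_Off_*\,|v-v_*|\dd v_*\dd v+4D .
\]
Now $|v-v_*|\le\frac1n\int(|v-z|+|v_*-z|)f(z)\dd z$. The double integral is therefore at most $\frac2n\big(\int_Of\dd v\big)\,I(\lambda/12)$, and
\begin{equation}\label{rec}
I(\lambda)\le\frac{1152}{\lambda^2}\,I(\lambda/12)+4D .
\end{equation}
In particular $I(48)\le\frac12I(0)+4D$. On the other hand, $I(0)\le I(48)+96\,rn^2$, since $|v-v_*|\le2N$. Hence $I(0)\le C(rn^2+D)$. Applying (\ref{rec}) four times, we conclude that
\[
I(\lambda)\le C\lambda^{-8}n^{3/2}p^{1/2}+CD\quad\mbox{for }\lambda\ge1 .
\]
The collisions not counted in $I(\lambda)$ satisfy $|v-v_*|\le2\lambda r$. Moreover, for any $\rho>0$ and any $v_*$,
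\[
\int_{\{|v-v_*|\le\rho\}}|v-v_*|M\dd v\le\rho\min\{1,C\rho^3\}\le C\rho^2 .
\]
Thus the first inequality in (\ref{B1}) gives
\[
B\le Cn\lambda^2r^2+4I(\lambda)\le C\big(\lambda^2p+\lambda^{-8}n^{3/2}p^{1/2}+D\big).
\]
We choose $\lambda=(n+1)^{1/6}$. Since $p\ge1$, the right-hand side is at most $C((n+1)^{1/3}p+D)$. In view of (\ref{pS}), Proposition \ref{P1} follows.
\qed

\subsection{Conclusion}

\begin{Proposition}\label{P3}
Let $\eta_\ep$ be given by (\ref{eta}). If
\begin{equation}\label{small}
R^{15}\,\ep^{5-3q}\,\eta_\ep\to0,
\end{equation}
then $\cE(t)+\cD(t)\le C\eta_\ep$ for a.a.\ $t\in(0,T)$.
\end{Proposition}

\bProof
By (\ref{step2}) and (\ref{omega}), there is $C_0\ge1$ such that, for a.a.\ $t$,
\[
\cE(t)+\cD(t)\le Y(t):=C_0\Big(\eta_\ep+\int_0^t\cE\dd t'+\frac{X(t)}\ep\Big).
\]
The function $Y$ is continuous and non-decreasing, and $Y(0)=C_0\eta_\ep\ge\ep$. Proposition \ref{P2} therefore applies at every time $t$, with the constant $Y(t)$. As long as $Y(t)\le3C_0e^{2C_0T}\eta_\ep$, it shows, thanks to (\ref{small}), that $C_0X(t)/\ep\le Y(t)/2$. Hence
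\[
Y(t)\le2C_0\Big(\eta_\ep+\int_0^tY\dd t'\Big),
\]
and Gronwall's lemma gives $Y(t)\le2C_0e^{2C_0T}\eta_\ep$. By continuity, this bound persists up to the time $T$.
\qed

\noindent
To return to $f$, we write $G-1=\beta(G)+\gamma(G)$ and use Lemma \ref{L1} and (\ref{unif}). For any compact $K\subset\R^3$ and a.a.\ $t\in(0,T)$,
\begin{equation}\label{final}
\int_K\va{w^2\Big|\frac{G-1}\ep-\psi_{\Ub}\Big|}\dd x\le C(K)\Big(\sqrt{\cE(t)}+\ep R^2+\|\vW_\ep(t)\|_{L^\infty}\Big).
\end{equation}
Suppose now that $q<5/3$. By (\ref{data}) and (\ref{disp0}), $\eta_\ep\to0$, so (\ref{small}) holds. Proposition \ref{P3} gives the first assertion of Theorem \ref{T1}. Since $\psi_{\Ub}=\ub\cdot v+\tb\,(|v|^2-5)/2$, the second follows from (\ref{final}) and (\ref{disp0}).
\qed

\section{Higher Reynolds numbers: Proof of Theorem \ref{T2}}\label{s:two}

For $q\ge5/3$ the factor $R^{15}\ep^{5-3q}$ in (\ref{small}) is unbounded, and (\ref{disp0}) is no longer sufficient. Under the hypotheses of Theorem \ref{T2} we may use (\ref{disp}) instead. It gives
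\[
\int_0^T\|\vW_\ep\|_{W^{1,\infty}}\dd t\le C\ep|\log\ep|\le C\ep^{q-1},
\]
because $q<2$. Thus $\eta_\ep\le C(\ep^\alpha+\ep^{q-1})$, and
\[
R^{15}\,\ep^{5-3q}\,\eta_\ep\le C|\log\ep|^{15}\big(\ep^{\alpha-(3q-5)}+\ep^{2(2-q)}\big)\to0 .
\]
Proposition \ref{P3} yields the announced bound on the relative entropy. Finally, (\ref{conv}) follows from (\ref{final}) and (\ref{disp}).
\qed

\end{document}
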